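\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\mathrm{vol}}
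\newcommand{\mld}{\mathrm{mld}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Alb}{\mathrm{Alb}}
\newcommand{\Kv}{K^{\mathrm{vir}}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\B}{\mathrm{B}}

\begin{document}

\title[Minimal model program on Bridgeland moduli spaces]{Minimal model program on\\ Bridgeland moduli spaces over arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any smooth projective surface and in any positive rank, Bridgeland wall-crossing in the direction of the canonical class runs the minimal model program. A moduli space of the expected dimension with canonical singularities keeps both properties as long as its general object is stable, and the stable base locus of the Bayer--Macr\`i line bundle is exactly the locus of unstable objects. As applications, we run the minimal model program of the Hilbert scheme $S^{[n]}$ by wall-crossing for every surface $S$, and we show that all minimal models of $S^{[n]}$ are smooth Bridgeland moduli spaces when $S$ has positive Kodaira dimension.
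\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a moduli space of stable sheaves over a smooth complex projective surface $S$, and let $K$ be the canonical class of $S$. By varying a Bridgeland stability condition $\sigma$ \cite{Bri07}, one obtains new moduli spaces $M_\sigma$, each with a nef line bundle $\ell_\sigma$ \cite{BM14a}. One expects that these spaces are birational models of $M$, that the $\ell_\sigma$ glue to a global Bayer--Macr\`i map, and that the stable base locus of $\ell_\sigma$ on $M$ consists of the $\sigma$-unstable sheaves.

For $\mathbb{P}^2$ this picture was proposed by Arcara, Bertram, Coskun, and Huizenga \cite{ABCH13} and established by Li and Zhao \cite{LZ18,LZ19}. Bertram and Coskun \cite{BC13} studied other rational surfaces. For K3 surfaces, Bayer and Macr\`i \cite{BM14b} showed that every minimal model of $M$ is some $M_\sigma$, and there are analogues for abelian and Enriques surfaces \cite{Yos16,NuY20}. Over an arbitrary surface, Liu \cite{Liu18} and Bolognese et al.\ \cite{BHL+16} computed the class of $\ell_\sigma$. Liu deduced a correspondence between Bridgeland walls and Mori walls, assuming that the global map exists. Mizuno and Yoshida \cite{MY26} and Nuer, Tajakka, and Tirabassi \cite{NTT26} have recently proved that $\ell_\sigma$ is ample. The remaining difficulty is that the objects appearing beyond a wall may be obstructed. A priori $M_\sigma$ can be nonnormal, and its main component can meet other components or contain new divisors.

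We show that none of this happens when the wall is crossed in the direction of the canonical class. The statement for one wall is Theorem~\ref{thm-wall}, and the main result is Theorem~\ref{thm-main}. Suppose that $M$ has the expected dimension and canonical singularities. Move $\sigma$ so that $\ell_\sigma$ runs through the ray $\ell+tK_M$. As long as the general object stays stable, it lies on a connected component $M_t$ of the moduli space which is a local complete intersection with canonical singularities. The varieties $M_t$ form the minimal model program of $M$ with scaling of $\ell$, and the stable base locus of $\ell+tK_M$ is the unstable locus. There is no restriction on the surface, on the positive rank, or on the size of the discriminant. If $S$ is not of general type, all the stability conditions $\sigma_{\omega,\beta}$ of Arcara and Bertram \cite{AB13} are allowed. Otherwise we need $4\omega^2>\vol(K)$.

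As a first application, we run the minimal model program of $S^{[n]}$ to its end by wall-crossing, for every surface (Theorem~\ref{thm-mmp}). The second application is the analogue of the theorem of Bayer and Macr\`i in positive Kodaira dimension (Theorem~\ref{thm-minimal}): every minimal model of $S^{[n]}$ is a smooth Bridgeland moduli space, and there are finitely many of them. Arbitrary $(-2)$-curves, singular fibers, and multiple fibers are allowed.

Several earlier results point in this direction. Toda \cite{Tod14} realized the minimal model program of $S$ itself by wall-crossing, and in \cite{Tod18} he interpreted wall-crossing on Calabi--Yau threefolds as a virtual minimal model program. Yamada \cite{Yam08} showed that, in rank $2$ and for large $c_2$, moving the polarization towards $K$ produces flips. The walls in our applications are of the types studied by Nakajima and Yoshioka \cite{NY11} for a blow-up, by Bellamy and Craw \cite{BeC20} for a Kleinian singularity, and by Yoshioka \cite{Yos20,Yos26} and Lo and Martinez \cite{LM22} for elliptic surfaces. Section~\ref{sec-hilb} overlaps with these works in special cases.

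The proof of the main theorem uses no vanishing of obstructions and no classification of walls. On the normalization of the main component, the virtual canonical bundle is the canonical class plus an effective conductor. On the other hand, its discrepancies cannot decrease at the wall. These two inequalities force the conductor to vanish.

We make no claim about the opposite direction, where the correspondence can fail (Example~\ref{ex-sign}). Also, a single ray may stop before the minimal model program does (Remark~\ref{rmk-end}).

\subsection*{Outline of the article}
Section~\ref{sec-stab} introduces coordinates on the stability conditions. Section~\ref{sec-line} treats the line bundles and proves the two inequalities. The main theorems are in Section~\ref{sec-main}, and the applications are in Section~\ref{sec-hilb}. Appendix~\ref{app} contains the termination argument. We use the terminology of \cite{KM98}.

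\section{Bridgeland stability conditions}\label{sec-stab}

Fix a primitive class $v=(r,c,\ch_2)\in K_{\mathrm{num}}(S)$ and a line bundle $\Lambda$ of class $c$. We assume that
$$r>0,\qquad \delta:=\frac{c^2-2r\,\ch_2}{r^2}\geq 0,$$
and we put $\mu:=c/r$. For $\beta\in N^1(S)$ write $\ch^\beta=e^{-\beta}\ch$.

\subsection{Coordinates}
Let $\omega,\beta\in N^1(S)$ with $\omega$ ample. The stability condition $\sigma_{\omega,\beta}$ has central charge
$$Z=-\ch_2^\beta+\tfrac12\omega^2\ch_0+\sqrt{-1}\,\omega.\ch_1^\beta,$$
and its heart $\A$ is the tilt of $\mathrm{Coh}(S)$ at the Mumford slope $\omega.\beta$. It has the support property and varies continuously with $(\omega,\beta)$; see \cite{AB13} and \cite[Section 6]{MS17}.

Let $\Omega$ be the open convex set of classes $D$ in the positive cone of $N^1(S)$ such that
$$D^2-\delta>\tfrac14\vol(K).$$
For $D\in\Omega$ put $\rho:=\sqrt{D^2-\delta}$ and $\beta:=\mu-D$. Choose an ample class $H$ with $H^2=1$, and consider $\sigma_{\rho H,\beta}$. Then $Z(v)$ has phase $\frac12$, and
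\begin{equation}\label{eq-theta}
\theta_D:=-\Re Z=\ch_2^\mu+D.\ch_1^\mu+\tfrac{\delta}{2}\,\ch_0
\end{equation}
is affine in $D$ and independent of $H$.

These are the stability conditions at the tops of the semicircular potential walls for $v$. By the nested wall theorem \cite{Mac14}, every $\sigma_{\omega,\beta}$ with $\Im Z(v)>0$ and $4\omega^2>\vol(K)$ has the same semistable objects of class $v$ as one of them.

\begin{lemma}\label{lem-H}
The category $\PP_D$ of $\sigma_{\rho H,\beta}$-semistable objects of phase $\frac12$ does not depend on $H$.
\end{lemma}
\begin{proof}
For a fixed object, belonging to this category is a closed condition on $H$. It is also open, because the stable factors remain stable for nearby $H$, and their phase remains $\frac12$ by (\ref{eq-theta}).
\end{proof}

The category $\PP_D$ is abelian of finite length. We call its simple objects \emph{$D$-stable}.

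\subsection{Walls}
We use the following standard facts (see \cite[Section 9]{Bri08} and \cite[Lemma 2.1]{MY26}). Given $D_0\in\Omega$, the subobjects in $\PP_{D_0}$ of objects of class $v$ have finitely many classes. For $D$ near $D_0$, an object $E$ of class $v$ lies in $\PP_D$ if and only if it lies in $\PP_{D_0}$ and $\theta_D(A)\leq0$ for all subobjects $0\neq A\subsetneq E$ in $\PP_{D_0}$. It is $D$-stable if and only if these inequalities are strict.

We call $D$ \emph{generic} if all objects of class $v$ in $\PP_D$ are stable. The nongeneric points lie locally on finitely many hyperplanes $\theta_D(a)=0$ with $a\notin\ZZ v$. Hence a compact segment in $\Omega$ starting at a very general point contains only finitely many nongeneric points.

\subsection{Vanishing of higher extensions}
Write $\mu_H^+$ and $\mu_H^-$ for the largest and the smallest Harder--Narasimhan slope of a sheaf.

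\begin{lemma}\label{lem-slopes}
Let $D\in\Omega$ and $E\in\PP_D$. For every ample $H$ with $H^2=1$,
$$\mu_H^+(\mathcal H^{-1}(E))\leq H.\beta-\rho,\qquad \mu_H^-(\mathcal H^{0}(E))\geq H.\beta+\rho.$$
Moreover, $\Ext^i(E,E)=0$ for $i\geq3$.
\end{lemma}
\begin{proof}
Let $G$ be the first Harder--Narasimhan factor of $\mathcal H^{-1}(E)$, or the last one of $\mathcal H^0(E)$. We may assume $\rk G>0$. In $\A$, either $G[1]$ is a subobject of $E$ or $G$ is a quotient of $E$. In both cases $\theta_D(G)\geq0$. The Bogomolov inequality and the Hodge index theorem give
$$\frac{\rho^2}{2}\rk G\leq\ch_2^\beta(G)\leq\frac{(H.\ch_1^\beta(G))^2}{2\rk G}.$$
This proves the two bounds.

Next, we can choose $H$ with $K.H<2\rho$. This is clear if $K$ is not pseudoeffective. Otherwise let $S\to S_0$ be the minimal model. Let the ray of $H$ approach the pullback of $K_{S_0}$, or the pullback of an ample class if $K_{S_0}\equiv0$. Then $K.H$ tends to $\sqrt{\vol(K)}<2\rho$. For such $H$ the bounds give
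$$\Ext^3(E,E)^*=\Hom(\mathcal H^0(E),\mathcal H^{-1}(E)\otimes K)=0.$$
The groups with $i>3$ vanish by Serre duality, since $E$ has cohomology only in degrees $-1$ and $0$.
\end{proof}

\section{Line bundles on Bridgeland moduli spaces}\label{sec-line}

\subsection{The Bayer--Macr\`i line bundle and the virtual canonical bundle}
Let $M_D$ be the good moduli space of objects of $\PP_D$ with class $v$ and determinant $\Lambda$. Its \emph{expected dimension} is $d:=\chi(\OO_S)-\chi(v,v)$.

Let $\EE$ be a family of objects of class $v$, and let $\pi$ be the projection to its base. To a linear form $\theta=\chi(u\otimes-)$ with $\theta(v)=0$ we attach the line bundle
$$\lambda(\theta):=\det R\pi_*(u\otimes\EE)^{-1}.$$
We fix classes $u\in K(S)$ for a basis of such forms, and extend $\lambda$ linearly to real forms and $\RR$-line bundles. The degree of $\lambda(\theta)$ on a smooth curve $C$ is $-\theta(Rp_{S*}\EE_C)$. Thus
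$$\ell_D:=\lambda(\theta_D)$$
is a positive multiple of the Bayer--Macr\`i class.

\begin{theorem}[{\cite[Theorem A]{MY26}; see also \cite{NTT26}}]\label{thm-ample}
For every $D\in\Omega$ the space $M_D$ is projective, and $\ell_D$ descends to an ample class on it.
\end{theorem}

Let $D$ be generic. A universal family $\EE$ exists \'etale locally on $M_D$, and
$$\mathbb E:=\bigl(R\pi_*R\sHom(\EE,\EE)_0[1]\bigr)^\vee$$
is an obstruction theory of rank $d$ by \cite[Theorem 4.1]{HT10}. Here the subscript denotes the traceless part. By Lemma~\ref{lem-slopes}, it is perfect in the sense of \cite{BF97}. Its determinant is the line bundle
$$\Kv:=\det R\pi_*R\sHom(\EE,\EE),$$
which is defined globally on $M_D$. Put
$$\eta(a):=\chi(a,v)-\chi(v,a)=rK.\ch_1^\mu(a).$$

\begin{lemma}\label{lem-K}
We have $\Kv\equiv\lambda(\eta)$ and $\theta_{D+trK}=\theta_D+t\eta$.
\end{lemma}
\begin{proof}
Over a smooth projective curve $C$, write $\ch(\EE)=v+\gamma+w\otimes[\mathrm{pt}]$. Since the determinant is fixed, $\gamma$ lies in $H^3(S)\otimes H^1(C)$. The class $w$ equals that of $Rp_{S*}\EE$ modulo $v$. By Grothendieck--Riemann--Roch, $\Kv.C=\chi(v,w)-\chi(w,v)=-\eta(w)$. The second formula follows from (\ref{eq-theta}).
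\end{proof}

\subsection{The conductor}

\begin{lemma}\label{lem-conductor}
Let $N$ be a scheme of finite type with a perfect obstruction theory $\mathbb E$ of rank $d$. Let $X\subset N$ be a reduced union of irreducible components along which $N$ is generically smooth of dimension $d$, and let $\nu:X^\nu\to X$ be the normalization.
\begin{enumerate}
\item[(a)] The generic identification of $\det\mathbb E$ with the canonical bundle gives $\nu^*\det\mathbb E=\OO(K_{X^\nu}+\Delta)$ with $\Delta\geq0$.
\item[(b)] If $\Delta=0$, then $X$ is an open subscheme of $N$, and it is a normal local complete intersection.
\end{enumerate}
\end{lemma}
\begin{proof}
The question is \'etale local. Near a point of $X$, choose an embedding of $N$ in a smooth variety $V$ of minimal dimension, with ideal $I$, and a minimal complex representing $\mathbb E$. Then $\mathbb E^0=\Omega_V|_N$, and $\mathbb E^{-1}$ maps onto $I/I^2$. So we may assume that
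$$I=(f_1,\dots,f_m),\qquad \mathbb E=[\OO_N^m\xrightarrow{df}\Omega_V|_N],\qquad m=\dim V-d.$$
Let $\mathcal K$ be the Koszul complex of $f_1,\dots,f_m$, which need not be exact. Applying $\mathcal Ext^m_V(-,\omega_V)$ to the map $\mathcal K\to\nu_*\OO_{X^\nu}$ gives the first arrow in
\begin{equation}\label{eq-cond}
\nu_*\omega_{X^\nu}\longrightarrow\det\mathbb E\longrightarrow\nu_*\nu^*\det\mathbb E.
\end{equation}
At the generic points of $X$ the $f_i$ form a regular sequence, and the composite is the adjunction isomorphism. So this isomorphism has no poles on $X^\nu$, which is (a).

If $\Delta=0$, the composite is an isomorphism, since both ends are reflexive on $X^\nu$. Trivialize $\det\mathbb E$. The image of the first arrow in (\ref{eq-cond}) is an ideal $J\subset\OO_N$ which is annihilated by the ideal of $X$ and maps onto $\nu_*\OO_{X^\nu}$. In particular, $J$ contains a unit at each point of $X$. Hence $N=X$ near $X$, and $\OO_X=\nu_*\OO_{X^\nu}$. Finally, $X$ has codimension $m$ in $V$ and is cut out by $m$ equations.
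\end{proof}

\subsection{Comparison of two families}
The next lemma uses elementary modifications in the manner of Langton \cite{Lan75}. A related comparison of Bayer--Macr\`i line bundles is \cite[Lemma 1.16]{MY26}.

\begin{lemma}\label{lem-compare}
Let $R$ be the local ring of a smooth curve at a closed point $0$. Let $\EE$ and $\EE'$ be families of simple objects of class $v$ over $R$, with isomorphic generic fibers and with special fibers $E,E'\in\PP_D$. There is a class $q$ such that, under the generic identification,
$$\lambda_\EE(\theta)=\lambda_{\EE'}(\theta)+\theta(q)[0]\quad\text{for all }\theta,\qquad \Kv_\EE=\Kv_{\EE'}+\eta(q)[0].$$
The class $q$ is a finite sum of classes of nonzero proper subobjects of $E$ in $\PP_D$. The sum is empty if and only if $E\cong E'$.
\end{lemma}
\begin{proof}
Since $\Ext^{<0}(E,E')=0$, the module $\Hom(\EE,\EE')$ is free of rank one, and a generator $\varphi$ restricts to a nonzero map $\varphi_0:E\to E'$. If $E\cong E'$, then $\varphi$ is an isomorphism. Otherwise let $I$ and $Q\neq0$ be the image and the cokernel of $\varphi_0$ in $\PP_D$. The object $Q$ has the class of the nonzero proper subobject $\ker\varphi_0\subset E$.

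Let $i$ be the inclusion of the special fiber, and define $\EE''$ by the triangle
$$\EE''\to\EE'\to i_*Q.$$
Its special fiber $E''$ is an extension of $I$ by $Q$, so it lies in $\PP_D$. The map $\varphi$ lifts to a map $\EE\to\EE''$, which is again nonzero on the special fiber. We repeat the construction until the map is an isomorphism.

To see that this stops, push the cone of $\varphi$ forward to an object $G\in\Db(S)$. The uniformizer acts nilpotently on $G$. The cone of this action is the cone of $\varphi_0$, whose $\A$-cohomology lies in degrees $-1$ and $0$. A nilpotent endomorphism of a nonzero object is neither injective nor surjective, so $G\in\A$ and $\Im Z(G)\geq0$. Each step lowers $\Im Z(G)$ by $\Im Z(Q)>0$, and only finitely many classes $[Q]$ can occur. So there are finitely many steps.

It remains to compute one step. The triangle gives $\lambda_{\EE''}(\theta)=\lambda_{\EE'}(\theta)+\theta(Q)[0]$. The two maps
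$$R\Hom(\EE'',\EE'')\longrightarrow R\Hom(\EE'',\EE')\longleftarrow R\Hom(\EE',\EE')$$
have cones $R\Hom(E'',Q)$ and $R\Hom(Q,E')$, respectively. Hence
$$\Kv_{\EE''}+\chi(v,Q)[0]=\Kv_{\EE'}+\chi(Q,v)[0].$$
We take for $q$ the sum of the classes $[Q]$ over all steps.
\end{proof}

\section{Wall-crossing in the canonical direction}\label{sec-main}

\begin{definition}
Let $D$ be generic. A connected component $M$ of the scheme $M_D$ is \emph{admissible} if it is normal of dimension $d$ and has canonical singularities.
\end{definition}

An admissible component is a local complete intersection, and $K_M=\Kv$. The Hilbert scheme $S^{[n]}$ is admissible for every surface. If $K.H<0$, so is every component of a moduli space $M_D$ of $H$-slope semistable sheaves, because $\Ext^2(E,E)=0$. Such an $H$ exists on every surface of Kodaira dimension $-\infty$.

We write $a(P,M)$ for the discrepancy of a prime divisor $P$ over $M$.

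\subsection{Crossing one wall}
Let $D_0\in\Omega$, and let $D_\pm=D_0\pm\varepsilon u$ be generic, where $u\in N^1(S)$ and $0<\varepsilon\ll1$.

\begin{theorem}\label{thm-wall}
Let $M_-\subset M_{D_-}$ be an admissible component, and let $U\subset M_-$ be the locus of $D_0$-stable objects. Assume that $U\neq\emptyset$, and that $\eta(A)\geq0$ for every subobject $A$ in $\PP_{D_0}$ of an object of $M_-$. Then the following hold.
\begin{enumerate}
\item[(a)] The closure $M_+$ of $U$ in $M_{D_+}$ is an admissible component.
\item[(b)] Let $p_\pm:W\to M_\pm$ be a common resolution. For each prime divisor $P\subset W$ there is a class $q_P$ such that
\begin{gather}
a(P,M_+)=a(P,M_-)+\eta(q_P),\label{eq-disc}\\
p_-^*\lambda(\theta)=p_+^*\lambda(\theta)+\sum_P\theta(q_P)P.\label{eq-lambda}
\end{gather}
It is a sum of classes of nonzero proper subobjects in $\PP_{D_0}$ of an object of $M_-$. The sum is empty if and only if $p_-(P)$ meets $U$.
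\end{enumerate}
\end{theorem}
\begin{proof}
The set $U$ is open in both moduli spaces. So $M_+$ is an irreducible component of $M_{D_+}$ along which $M_{D_+}$ is generically smooth of dimension $d$. By Lemma~\ref{lem-conductor}(a), the pullback of $\Kv$ to the normalization $M_+^\nu$ is $K_{M_+^\nu}+\Delta$ with $\Delta\geq0$.

Let $W$ be a common resolution of $M_-$ and $M_+^\nu$. Take a general curve meeting $P$ transversally at a general point. The two maps from this curve are given by families of objects of $\PP_{D_0}$, since the Brauer group of a curve vanishes. These families agree generically. Let $q_P$ be the class given by Lemma~\ref{lem-compare}. An object is $D_0$-stable if and only if it is both $D_-$-stable and $D_+$-stable. So the two special fibers are isomorphic if and only if $p_-(P)$ meets $U$. We obtain (\ref{eq-lambda}), and also
$$p_-^*K_{M_-}=p_+^*(K_{M_+^\nu}+\Delta)+\sum_P\eta(q_P)P.$$
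Over the smooth locus of $U$, both sides are identified with the canonical bundle by the same Kodaira--Spencer map. Therefore
$$a(P,M_+^\nu,\Delta)=a(P,M_-)+\eta(q_P)\geq0.$$
If $P$ is a divisor on $M_+^\nu$, the left side is minus the coefficient of $P$ in $\Delta$. Hence $\Delta=0$. By Lemma~\ref{lem-conductor}(b), $M_+$ is normal and open in $M_{D_+}$. The last formula is now (\ref{eq-disc}). It holds for every $W$, so $M_+$ has canonical singularities.
\end{proof}

\subsection{The minimal model program with scaling}
Let $D\in\Omega$ be very general, and let $M\subset M_D$ be an admissible component. Put
$$D_t:=D+trK,\qquad \ell_t:=\lambda(\theta_{D_t}).$$
By Lemma~\ref{lem-K}, we have $\ell_t\equiv\ell_0+tK_M$ on $M$. Let $\tau\in(0,\infty]$ be the supremum of those $t$ for which $D_t\in\Omega$ and some object of $M$ is $D_s$-stable for all $s\in[0,t]$. For $t<\tau$ with $D_t$ generic, let $M_t\subset M_{D_t}$ be the closure of the set of $D_t$-stable objects of $M$.

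The \emph{stable base locus} of an $\RR$-line bundle is the intersection of the supports of the effective $\RR$-divisors which are $\RR$-linearly equivalent to it.

\begin{theorem}\label{thm-main}
Let $0\leq t<\tau$ with $D_t$ generic.
\begin{enumerate}
\item[(a)] The variety $M_t$ is a connected component of $M_{D_t}$. It is a local complete intersection with canonical singularities, and it is terminal if $M$ is terminal.
\item[(b)] The map $M\dashrightarrow M_t$ is a birational contraction, and $M_t$ is the ample model of $\ell_t$ on $M$.
\item[(c)] The stable base locus of $\ell_t$ on $M$ is the set of objects which are not $D_t$-stable.
\item[(d)] The family of objects parameterized by $M_t$ changes only at finitely many values $s\in(0,\tau)$. At each of them there are birational morphisms
$$M_{s-\varepsilon}\longrightarrow Y_s\longleftarrow M_{s+\varepsilon}.$$
The first has relatively ample anticanonical class. The second contracts no divisor and has relatively ample canonical class.
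\end{enumerate}
In particular, if $\tau=\infty$, then the canonical class of $M_t$ is nef for $t\gg0$.
\end{theorem}
\begin{proof}
Let $s<\tau$ with $D_s$ not generic. Let $A$ be a nonzero proper subobject in $\PP_{D_s}$ of a $D_{s-\varepsilon}$-stable object. Then
$$0>\theta_{D_{s-\varepsilon}}(A)=-\varepsilon\eta(A).$$
So Theorem~\ref{thm-wall} applies at each wall, and $M_t$ is admissible by induction. Moreover, by (\ref{eq-disc}) the discrepancy of every divisor centered outside $U$ increases strictly, and in particular becomes positive. Hence $M_{s+\varepsilon}\setminus U$ contains no divisor, and terminal singularities are preserved. This proves (a) and the first half of (b).

Let $s_1<\dots<s_k$ be the nongeneric values in $(0,t)$. Let $U_t\subset M$ be the open set of objects which are $D_s$-stable for all $s\in[0,t]$. Choose a common resolution $W$ of all the models, with maps $p:W\to M$ and $p':W\to M_t$, such that $p^{-1}(M\setminus U_t)$ is a divisor. Let $q_{P,i}$ be the class attached to $P$ at $s_i$. Since $\theta_{D_{s_i}}(q_{P,i})=0$, summing (\ref{eq-lambda}) gives
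\begin{equation}\label{eq-zariski}
p^*\ell_t=p'^*\ell_t+G,\qquad G=\sum_P\sum_{i=1}^k(t-s_i)\,\eta(q_{P,i})\,P.
\end{equation}
All terms are nonnegative. If $P$ lies over $M\setminus U_t$, then the first wall which destabilizes the general object of $p(P)$ contributes a positive term. So $G$ is effective with support $p^{-1}(M\setminus U_t)$. Its components have positive discrepancy over $M_t$, so they are $p'$-exceptional. As $\ell_t$ is ample on $M_t$ by Theorem~\ref{thm-ample}, this proves (b).

By the negativity lemma \cite[Lemma 3.39]{KM98}, every effective divisor equivalent to $p^*\ell_t$ contains $G$. Hence the stable base locus of $\ell_t$ on $M$ is $M\setminus U_t$. The $D_t$-stable objects of $M$ form an open subset of both $M$ and $M_t$, on which the two families agree. So $G$ vanishes over this subset, which therefore equals $U_t$. This proves (c).

For (d), let $Y_s$ be the normalization of the closure of $U$ in $M_{D_s}$. Both $M_{s\pm\varepsilon}$ map birationally to $Y_s$, and $\ell_s$ is pulled back from $Y_s$. The class $\ell_s\pm\varepsilon K_{M_{s\pm\varepsilon}}$ is ample on $M_{s\pm\varepsilon}$. This gives the signs, and we have seen that $M_{s+\varepsilon}\setminus U$ contains no divisor. There are finitely many steps by Lemma~\ref{lem-termination}.

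Finally, if $\tau=\infty$, then $\ell_0+tK_{M'}$ is ample on the last model $M'$ for all $t\gg0$. So $K_{M'}$ is nef.
\end{proof}

\begin{remark}\label{rmk-end}
Suppose that $\tau<\infty$. Then either the ray leaves $\Omega$ at $\tau$, or $D_\tau\in\Omega$ and the general object becomes strictly semistable. In the second case $\ell_\tau$ defines a contraction $M_{\tau-\varepsilon}\to Y_\tau$ with relatively ample anticanonical class, as in the proof of (d). By (\ref{eq-zariski}), it is of fiber type if $\ell_\tau$ is not big on $M$. It can also be birational. In that case one has to change direction before $\tau$ in order to continue, as we do in Theorem~\ref{thm-mmp}.
\end{remark}

\section{Application: Hilbert schemes of points}\label{sec-hilb}

Let $v=(1,0,-n)$ with $n\geq2$, and let $\Lambda=\OO_S$. Then
$$\theta_D=\ch_2+D.\ch_1+n\,\ch_0.$$
A divisor $N$ on $S$ induces a divisor $\widetilde N$ on $S^{[n]}$. Let $\B$ be the divisor of nonreduced subschemes. On $S^{[n]}$ we have
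\begin{equation}\label{eq-hilb}
\ell_D\equiv\widetilde D+\tfrac12\widetilde K-\tfrac12\B,\qquad K_{S^{[n]}}=\widetilde K;
\end{equation}
the first formula is the decomposition of \cite{Liu18,BHL+16}. By \cite{Fog73}, the space $N^1(S^{[n]})$ is spanned by the classes $\widetilde N$, the class $\B$, and pullbacks under the Albanese map $\mathrm{alb}:S^{[n]}\to\Alb(S)$.

\subsection{Vertical walls}
Let $L$ be a nef integral divisor on $S$. Call a curve $C$ \emph{vertical} if $L.C=0$. Let $\Omega_L\subset\Omega$ be the open convex set of classes $D$ such that $D-2nL$ is ample and $D^2>3n+\vol(K)$.

\begin{lemma}\label{lem-vertical}
Let $D\in\Omega_L$, and let $E\in\PP_D$ have class $v$.
\begin{enumerate}
\item[(a)] The object $E$ and its stable factors are sheaves. One factor has rank one. Every other factor $T$ is pure of dimension one, has vertical support, and satisfies $D.\ch_1(T)<2n$.
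\item[(b)] The torsion subsheaf $E_{\mathrm{tor}}$ has vertical support. Put $H=D/\sqrt{D^2}$. A surjection of sheaves $E\to I$, with $I$ torsion and $D.\ch_1(I)\leq D.\ch_1(E_{\mathrm{tor}})$, is a surjection in $\A$.
\item[(c)] If $E=I_Z$ is an ideal sheaf which is not $D$-stable, then there is a connected vertical divisor $\Gamma>0$ with
$$\operatorname{length}(Z\cap\Gamma)=D.\Gamma-\tfrac12\Gamma^2.$$
\item[(d)] If $D.C>2n$ for all vertical curves $C$, then $M_D=S^{[n]}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $H=D/\sqrt{D^2}$, and put $x:=H.\ch_1^\beta$. Lemma~\ref{lem-slopes} gives
$$x(A)\geq\rho\,\bigl(\rk\mathcal H^{-1}(A)+\rk\mathcal H^0(A)\bigr)\qquad\text{for }A\in\PP_D,$$
while $x(E)=\sqrt{\rho^2+2n}<2\rho$. So exactly one stable factor has $\mathcal H^0$ of rank one, and the torsion-free sheaves $\mathcal H^{-1}$ all vanish. The factors $T$ of rank zero are pure, since points have phase $1$. They satisfy $x(T)\leq x(E)-\rho$, that is,
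$$D.\ch_1(T)\leq D^2-\rho\sqrt{D^2}<2n.$$
Since $D-2nL$ is ample, their support is vertical. This proves (a).

By Lemma~\ref{lem-slopes} we have $x(E/E_{\mathrm{tor}})\geq\rho$, so the same bound holds for $E_{\mathrm{tor}}$. The torsion-free quotient of $\ker(E\to I)$ then has $x\geq\rho-x(I)\geq2\rho-x(E)>0$. Hence this kernel lies in $\A$, which proves (b).

In (c), a stable subobject of $I_Z$ has rank one, so there is a stable quotient $T$ of rank zero. The kernel of $I_Z\to T$ has finite colength in $\OO_S(-\Gamma)$ for an effective divisor $\Gamma$. As $T$ is pure, it is the ideal of $Z\cap\Gamma$ in $\OO_\Gamma$. The formula says that $\theta_D(T)=0$, and $\Gamma$ is connected because $T$ is stable.

By (a), the convex set described in (d) contains only generic points. It contains the large multiples of an ample class, which lie in the Gieseker chamber \cite{LQ14,Mac14}.
\end{proof}

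\subsection{Running the minimal model program}

\begin{theorem}\label{thm-mmp}
For every smooth projective surface $S$ there is a sequence of divisorial contractions and flips
$$S^{[n]}=X_0\dashrightarrow X_1\dashrightarrow\dots\dashrightarrow X_N$$
ending with a minimal model or a Mori fiber space, with the following property. Each step is a wall-crossing between connected components of moduli spaces of Bridgeland stable objects of class $(1,0,-n)$, over $S$ or over a smooth contraction of $S$.
\end{theorem}
\begin{proof}
For $S=\mathbb P^2$ this is due to Li and Zhao \cite{LZ18,LZ19}. If $K$ is nef, then $S^{[n]}$ is minimal. Any other surface is an iterated blow-up of a surface with nef canonical class or of a $\mathbb P^1$-bundle over a curve. So it suffices to treat one blow-up and a $\mathbb P^1$-bundle.

\emph{A blow-up.} Let $f:S\to S'$ contract a $(-1)$-curve $C$, and let $L$ be the pullback of an ample divisor. Take $D$ very general near $mL-(2n+1)C$ with $m\gg0$, so that $M_D=S^{[n]}$. Follow the ray to a generic point with $0<D_t.C<\frac12$. For large $m$ this segment lies in $\Omega_L$. By Lemma~\ref{lem-vertical}(c), the sheaves $I_Z$ with $Z\cap C=\emptyset$ stay stable, so $t<\tau$.

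Write $D_t+\frac12K=f^*N'+eC$. Then $e>0$, and $A':=\widetilde{N'}-\frac12\B$ is ample on $S'^{[n]}$ because $m\gg0$. The birational contraction $g:S^{[n]}\dashrightarrow S'^{[n]}$ contracts only $\widetilde C$, and $\ell_t\equiv g^*A'+e\widetilde C$ by (\ref{eq-hilb}). Thus $S'^{[n]}$ is the ample model of $\ell_t$. By Theorem~\ref{thm-main}(b), $M_t\cong S'^{[n]}$. We continue with $S'$.

\emph{A $\mathbb P^1$-bundle.} Let $L$ be a fiber. Take $D=A+mL$, where $A$ is ample and very general with $A.L>2n$, and $m\gg0$. Define $t_1$ by $D_{t_1}.L=1$. The segment from $D$ to $D_{t_1}$ lies in $\Omega_L$. A general $Z$ is reduced and has at most one point on each fiber. By Lemma~\ref{lem-vertical}(c), $I_Z$ is stable for all $t<t_1$.

Since $(D_{t_1}+\frac12K).L=0$, the class $\ell_{t_1}$ has degree zero on the curves obtained by moving one point of $Z$ along its fiber. These curves cover a dense subset, so $\ell_{t_1}$ is not big. As in Remark~\ref{rmk-end}, it defines a contraction of fiber type of the last model, with relatively ample anticanonical class.

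It remains to see that in both cases each contraction is extremal. Assume by induction that $X_i$ is $\QQ$-factorial. Then $N^1(X_i)$ is spanned by the classes $\lambda(\theta)$ and by pullbacks from $\Alb(S)$. By the cone theorem, the face contracted at time $s$ is spanned by rational curves. The numerical class of a rational curve is determined by the class $w=[Rp_{S*}\EE]\in K_{\mathrm{num}}(S)/\ZZ v$ of its family. For a contracted curve, $\theta_{D_s}(w)=0$. As $D$ is very general, this equation determines $w$ up to a scalar. So the face is a ray. By Theorem~\ref{thm-main}(d), a birational step is then a divisorial contraction or a flip, and $X_{i+1}$ is again $\QQ$-factorial.
\end{proof}

\subsection{All minimal models}
Assume now that $S$ has positive Kodaira dimension. A \emph{minimal model} of $S^{[n]}$ is a projective $\QQ$-factorial terminal variety with nef canonical class, together with a birational map to $S^{[n]}$. The notion depends only on the birational class of $S$, so we assume that $S$ is minimal.

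Take $L=K$. If $S$ is of general type, the vertical curves are the $(-2)$-curves, and we put $\mathcal R:=\Omega_K$. If $S$ is elliptic with general fiber $F$, then $K$ is numerically a positive multiple of $F$, and the vertical curves are the components of fibers. In this case we put
$$\mathcal R:=\{D\in\Omega_K: D.F>2\}.$$

\begin{theorem}\label{thm-minimal}
Let $S$ be a minimal surface of positive Kodaira dimension.
\begin{enumerate}
\item[(a)] For generic $D\in\mathcal R$, the moduli space $M_D$ is smooth and irreducible, and it is a minimal model of $S^{[n]}$.
\item[(b)] The strict transforms of the ample classes $\ell_D$ glue to a global Bayer--Macr\`i map $\hat\ell:\mathcal R\to N^1(S^{[n]})$, and
$$\hat\ell(D)\equiv\widetilde D-\tfrac12\B\pmod{\RR\widetilde K}.$$
\item[(c)] Every minimal model of $S^{[n]}$ is $M_D$ for some generic $D\in\mathcal R$. There are finitely many of them.
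\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Step 1: smoothness.} Let $E$ be $D$-stable of class $v$. Suppose that a nonzero map $E\to E\otimes K$ has torsion image $I$. By Lemma~\ref{lem-vertical}(b), $I$ is vertical and is a quotient of $E$ in $\A$, so $\theta_D(I)>0$. Also $I\otimes K^{-1}$ is a subobject of $E$, so $\theta_D(I\otimes K^{-1})<0$. These numbers are equal because $K.\ch_1(I)=0$, a contradiction. Hence $\Hom(E,E\otimes K)$ injects into
$$\Hom(E/E_{\mathrm{tor}},(E/E_{\mathrm{tor}})\otimes K)=H^0(K).$$
So $\Ext^2(E,E)_0=0$, and $M_D$ is smooth of dimension $2n$.

\emph{Step 2: the loci created at a wall.} Let $D_0\in\mathcal R$ be a very general point of a wall. The classes of rank zero killed by $\theta_{D_0}$ are then all proportional. Let $D_+$ be a nearby point on the side where $\theta_{D_+}$ is negative on the stable factors of rank zero. Let $Y$ be an irreducible component of the locus in $M_{D_+}$ of objects which are not $D_0$-stable. We claim that
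\begin{itemize}
\item $Y$ has codimension at least $1$;
\item $Y$ has codimension at least $2$, unless $S$ is elliptic and the wall has the form $D.F=\mathrm{const}$.
\end{itemize}

An object $E\in Y$ has no quotient of rank zero in $\PP_{D_0}$. So there is an exact sequence
$$0\to T\xrightarrow{\ \varphi\ }E\to A\to0$$
in $\PP_{D_0}$ with $T$ stable of rank zero. Put $\Gamma:=\ch_1(T)$ and $k:=D_0.\Gamma$. Since $K.\Gamma=0$, we have $\chi(T,E)=\chi(T)=-k$. Thus $k$ is a positive integer, and
$$\ext^1(T,E)\geq k+1.$$
The sheaves $T$ and $T\otimes K$ are Simpson stable of the same slope. Hence $\ext^1(T,T)\leq2+\Gamma^2$, with equality if and only if $T\cong T\otimes K$. As $\Gamma^2$ is even and nonpositive, it is $0$ or $-2$.

Suppose that a nonzero map $E\to A\otimes K$ has torsion image $I$. The argument of Step 1, with weak inequalities, gives $\theta_{D_0}(I)=0$. Then $I$ is a quotient of $E$ of rank zero in $\PP_{D_0}$, which is impossible. So $\Hom(E,E\otimes K)\to\Hom(E,A\otimes K)$ is an isomorphism, both sides being $H^0(K)$. By Serre duality $\Ext^2(A,E)\to\Ext^2(E,E)$ is injective, and therefore
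$$\Ext^1(E,E)\longrightarrow\Ext^1(T,E),\qquad\alpha\mapsto\alpha\varphi,$$
is surjective.

Now let the determinant vary, and replace $Y$ by its orbit under $\Pic^0(S)$. This does not change the codimension. Choose an irreducible family of triples $(E,T,\varphi)$ dominating $Y$, and let $e\leq2+\Gamma^2$ be the dimension of its image in the moduli space of the sheaves $T$. At a general triple, each tangent vector $\alpha$ to $Y$ lifts to the family. So $\alpha\varphi=\varphi\xi$, where $\xi$ lies in a fixed $e$-dimensional subspace of $\Ext^1(T,T)$. It follows that
$$\operatorname{codim}Y\geq k+1-e.$$
If $\Gamma^2=-2$, this is at least $2$. If $\Gamma^2=0$, then $S$ is elliptic and $\Gamma$ is proportional to $F$, so the wall has the stated form.

It remains to exclude $k=1$ and $e=2$. In that case $D_0.\Gamma<D_0.F$, so all stable sheaves of this class are supported on multiple fibers. They have $\chi=-1$, so their moduli space is fine and projective. Its tangent spaces have dimension at most $2$. A $2$-dimensional component $V$ is thus a smooth projective surface, and its members satisfy $T\cong T\otimes K$. Distinct members are orthogonal in $\Db(S)$, since $\Gamma^2=0$. By \cite[Theorem 1.1]{Bri99}, the universal sheaf gives an equivalence $\Db(V)\to\Db(S)$. But every object in its image is supported on the multiple fibers. This contradiction proves the claim.

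\emph{Step 3: proof of} (a). Join a point as in Lemma~\ref{lem-vertical}(d) to the chamber of $D$ by a very general segment in $\mathcal R$. Consider the first wall at which a given $I_Z$ ceases to be stable, and let $\Gamma$ be as in Lemma~\ref{lem-vertical}(c).
\begin{itemize}
\item If $\Gamma^2<0$, then $Z$ has length at least $2$ along the finitely many negative vertical curves.
\item If $\Gamma$ is a multiple of a nonmultiple fiber, then $Z$ has length at least $3$ along this fiber, because $D.F>2$.
\item Otherwise $Z$ meets a multiple fiber.
\end{itemize}
The first two conditions have codimension $2$. So the general $I_Z$ stays stable. The only divisors which can be destabilized are the $\widetilde C$ with $C$ a component of a multiple fiber.

The walls are hyperplanes $D.\Gamma=k$ with $k<2n$, and the segment starts where $D.\Gamma>2n$. So it crosses each wall towards the side called $D_+$ above. By Step 2 no new component appears, and $M_D$ is irreducible. By Lemma~\ref{lem-vertical}(a), $\eta$ vanishes on all stable factors. Hence Theorem~\ref{thm-wall} shows that $M_D$ and $S^{[n]}$ have the same discrepancies. Both are smooth, so they are isomorphic in codimension one, and $K_{M_D}$ is nef.

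We also note that there are finitely many walls. Indeed, a connected vertical divisor $\Gamma>0$ with $\Gamma^2\geq-2$ belongs to a finite list, up to adding whole fibers. The inequalities $D.\Gamma<2n$ and $D.F>2$ bound the number of these fibers.

\emph{Step 4: proof of} (b). By (\ref{eq-lambda}), the strict transform $\hat\ell(D)$ extends continuously across the walls. By Step 3, comparing the two families of objects gives
$$\hat\ell(D)=\ell_D-\sum_Cg_C(D)\,\widetilde C\qquad\text{on }S^{[n]},$$
where $C$ runs over the components of multiple fibers. Each function $g_C$ is continuous and piecewise affine, and it vanishes on the Gieseker chamber. By Step 2 it can bend only along hyperplanes $D.F=\mathrm{const}$. So $g_C(D)$ depends only on $D.F$.

Put $G:=\sum g_C(D)C$, and let $C$ be a component of a reducible multiple fiber. Let $\gamma_C\subset S^{[n]}$ be the curve obtained by moving one point along $C$ and fixing $n-1$ general points. Such curves sweep out a divisor, and $\hat\ell(D)$ is movable. Hence
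$$0\leq\hat\ell(D).\gamma_C=D.C-G.C.$$
We can make $D.C$ arbitrarily small within $\mathcal R$ without changing $D.F$, and so without changing $G$. Thus $G.C\leq0$ for every such $C$. Since $G.F=0$, equality holds throughout. By Zariski's lemma $G$ is numerically a multiple of $F$, hence of $K$. Now (b) follows from (\ref{eq-hilb}).

\emph{Step 5: proof of} (c). A minimal model $X$ is isomorphic to $S^{[n]}$ in codimension one \cite[Theorem 3.52]{KM98}. So its ample cone is an open set of movable classes in $N^1(S^{[n]})$. Write a general such class as
$$A=b\,(\widetilde{D_1}-\tfrac12\B)+\mathrm{alb}^*\alpha.$$
It has positive degree on any family of curves which sweeps out a divisor. We apply this to three families of rational curves, on which $\mathrm{alb}^*\alpha$ has degree zero.
\begin{itemize}
\item The general fibers of the Hilbert--Chow morphism in $\B$ give $b>0$.
\item The curves $\gamma_C$, for $C$ a $(-2)$-curve, give $D_1.C>0$.
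\item If $S$ is elliptic, move two points in a pencil of degree $2$ on a smooth fiber. This curve has degree $D_1.F$ on $\widetilde{D_1}$ and degree $4$ on $\B$. It gives $D_1.F>2$.
\end{itemize}
Thus $D_1$ is ample over the canonical model of $S$. So $D:=D_1+mK$ lies in $\mathcal R$ for $m\gg0$, and it is generic because $A$ is general.

Let $\Theta$ be ample on $\Alb(S)$. The Albanese map is regular on both $X$ and $M_D$, and $\widetilde K$ is nef on both. By (b), the class
$$A+m'(\widetilde K+\mathrm{alb}^*\Theta)$$
is ample on both $X$ and $M_D$ for $m'\gg0$. These varieties are isomorphic in codimension one, so the birational map between them is an isomorphism. Finiteness follows from the finiteness of the walls.
\end{proof}

\begin{corollary}
Let $S$ be a minimal surface of Kodaira dimension one. Let $M$ be a moduli space of stable sheaves of rank at least $2$ and coprime fiber degree, for a polarization close to the fiber class. Assume that $\dim M\geq h^1(\OO_S)+4$. Then every minimal model of $M$ is smooth, and it is a connected component of a moduli space of Bridgeland stable objects in $\Db(S)$. Here the determinant is not fixed.
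\end{corollary}
\begin{proof}
By \cite[Theorem 1.1]{Bri98}, $M$ is birational to $\Pic^0(J)\times J^{[n]}$, where $J$ is a minimal elliptic surface with $\Db(J)\cong\Db(S)$. The assumption on the dimension says that $n\geq2$. Repeat Step 5 with the abelian variety $\Pic^0(J)\times\Alb(J)$. It shows that every minimal model is $\Pic^0(J)\times M_D$ for some $D$. This is a connected component of the moduli space of $D$-stable objects of class $(1,0,-n)$ over $J$. Transport the stability condition to $\Db(S)$.
\end{proof}

\begin{example}\label{ex-sign}
The direction of the wall-crossing matters. Let $S$ be a $\mathbb P^1$-bundle over a nonhyperelliptic curve of genus at least $3$, with a negative section $C$ and a section $L$ disjoint from $C$. Then $C$ is the only vertical curve, and $K.C>0$. Take $n=2$, and decrease $D.C$ within $\Omega_L$.

By Lemma~\ref{lem-vertical}(c), the first wall is $D.C-\frac12C^2=2$. It destabilizes the sheaves $I_Z$ with $Z\subset C$, by the sequences
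$$0\to\OO_S(-C)\to I_Z\to\OO_C(-Z)\to0.$$
Here $\eta(\OO_S(-C))<0$. Since $\OO_C(-Z)$ determines $Z$, the map from $S^{[2]}$ to the moduli space on the wall is injective. So $\ell_D$ is still ample on $S^{[2]}$ on the wall and just beyond it. There its stable base locus is empty, although the unstable locus is not.
\end{example}

\appendix

\section{Termination for local complete intersections}\label{app}

The following lemma is Shokurov's termination argument \cite{Sho04}. For local complete intersections it is unconditional, by a theorem of Ein and Musta\c t\u a.

\begin{lemma}\label{lem-termination}
There is no infinite sequence $X_0\dashrightarrow X_1\dashrightarrow\cdots$ of birational maps between projective local complete intersections with canonical singularities such that, for each $i$:
\begin{enumerate}
\item[(a)] the map restricts to an isomorphism $X_{i-1}\setminus Z_i\cong X_i\setminus Z_i^+$, where $Z_i\neq\emptyset$ and $Z_i^+$ are proper closed subsets;
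\item[(b)] $a(P,X_i)>a(P,X_{i-1})$ for every divisor $P$ centered in $Z_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d$ be the dimension. The minimal log discrepancy $\mld(x)$ is a lower semicontinuous function of the closed point $x\in X_i$ by \cite{EM04}. In particular, it is at most $d$. If $x$ is a general point of a proper subvariety $V$, then $\mld(x)-\dim V$ is the least log discrepancy of a divisor with center $V$ \cite[Section 2]{Amb99}.

Suppose that the sequence is infinite. Let $a_i\in\{1,\dots,d\}$ be the least log discrepancy over $X_{i-1}$ of a divisor centered in $Z_i$. After discarding finitely many terms, there is an $a$ such that $a_i\geq a$ for all $i$, with equality infinitely often. Choose $e$ such that, for infinitely many $i$, the set $Z_i$ contains an $e$-dimensional center of a divisor of log discrepancy $a$. Put
$$W_i:=\{x\in X_i:\mld(x)\leq a+e\}.$$
These sets are closed, and $W_{i-1}\setminus Z_i=W_i\setminus Z_i^+$.

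By (b), every divisor centered in $Z_i^+$ has log discrepancy greater than $a$ over $X_i$. So $\dim(W_i\cap Z_i^+)<e$. Let $h_i$ be the dimension of the span of the algebraic classes in $H_{2e}(W_i,\QQ)$. Restriction to the Borel--Moore homology of $W_i\setminus Z_i^+$ is injective on this span. Hence $h_i\leq h_{i-1}$. The inequality is strict whenever $W_{i-1}\cap Z_i$ contains a subvariety of dimension $e$, because its class is nonzero by projectivity and restricts to zero. This happens infinitely often, which is absurd.
\end{proof}

\end{document}
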